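# Time changes of horocycle flows: Möbius orthogonality in every model, and the sharp regularity for disjointness of rescalings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flaminio and Forni proved that a non-trivial smooth time change of a horocycle flow has disjoint rescalings, and that its uniquely ergodic models are Möbius orthogonal. We improve both theorems. In the second we remove non-triviality, and obtain cancellation in short intervals against all 1-bounded multiplicative functions. In particular, horocycle flows on compact quotients have the strong MOMO property. For the first we find the regularity threshold: it holds for $C^1$ time changes and fails for every modulus of continuity weaker than Lipschitz.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb R)$, and let $M=\Gamma\backslash G$ be compact, with Haar probability measure $m$. Put
$$X=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},$$
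and $g_t(x)=xe^{tX}$, $h_t(x)=xe^{tU}$. For continuous $\tau>0$, let $h^\tau$ be the time change with generator $U/\tau$.

Write $I_TF=\int_0^TF\circ h_s\,ds$. A function $F$ is a *coboundary* if there is a measurable *transfer function* $v$ with $I_TF=v\circ h_T-v$ a.e., for each $T$. Functions that differ by a coboundary give isomorphic time changes. We call $\tau$ *trivial* if $\tau-\int\tau\,dm$ is a coboundary.

### Known results

Bourgain, Sarnak and Ziegler [BSZ] proved that every horocycle orbit is orthogonal to the Möbius function $\mu$. Kanigowski, Lemańczyk and Ulcigrai [KLU] proved disjointness of rescalings for a class of non-trivial $\tau\in W^6$. Flaminio and Forni [FF] obtained the following for non-trivial $\tau\in W^s$, $s>2$:

1. The flows $(h^\tau_{pt})$ and $(h^\tau_{qt})$ are disjoint for $0<p<q$.
2. Every uniquely ergodic model of $h^\tau_1$ is Möbius orthogonal.

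The second statement is deduced from the first. This method cannot treat trivial $\tau$, for which all rescalings are isomorphic. The following problems remained.

* Is every trivial time change Möbius orthogonal? This is asked in [FF].
* Is every uniquely ergodic model of the horocycle flow Möbius orthogonal, and is the convergence in [BSZ] uniform in the point? See [FKL, Question 5], [AKLR] and [KLU].
* Does the horocycle flow have the strong MOMO property (3) below? This is recorded as open in April 2026 in [ADKL].

For logarithmic averages, Möbius orthogonality of all uniquely ergodic zero-entropy systems is due to Frantzikinakis and Host [FH]. All averages below are ordinary ones.

### New results

Let $\mathcal M$ be the set of multiplicative functions $u:\mathbb N\to\mathbb C$ with $|u|\le1$. For a homeomorphism $S$ of a compact metric space $Y$ and $f\in C(Y)$, put
$$\mathcal A_H(f,u;n)=\sup_{y\in Y}\Big|\frac1H\sum_{k=0}^{H-1}u(n+k)f(S^ky)\Big|.$$
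Say that an ergodic flow $(T_t)$ on a standard probability space has **property (W)** if, for all positive integers $p,q$, every ergodic joining of $(T_{pt})$ and $(T_{qt})$ is weakly mixing.

**Theorem A.** *Let $(T_t)$ have property (W). Let $(Y,S)$ be a uniquely ergodic system that is measure-theoretically a factor of $T_1$. Then, for every $f\in C(Y)$ of mean zero,*
$$\lim_{H\to\infty}\ \sup_{N\ge H}\ \sup_{u\in\mathcal M}\ \frac1N\sum_{n\le N}\mathcal A_H(f,u;n)=0.\tag{1}$$
*Property (W) holds for:*

* *(a) $h^\tau$ for every positive $\tau\in C^1(M)$, and for every trivial positive $\tau\in C(M)$;*
* *(b) every aperiodic ergodic flow with the finite extension joining property;*
* *(c) every ergodic unipotent flow on a finite-volume quotient of a connected semisimple Lie group with finite centre.*

The *finite extension joining property* means that every non-product ergodic joining with an ergodic flow is a finite extension of that second flow. It follows from Ratner's property and its variants [Ra83, FaK].

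For any interval $J\subset\mathbb N$ we have
$$\Big|\sum_{n\in J}u(n)f(S^ny)\Big|\le\sum_{n\in J}\mathcal A_H(f,u;n)+2H\|f\|_\infty .$$
For $u=\mu$ and constant $f$, the short-interval estimate is the Matomäki–Radziwiłł theorem [MR]. So Theorem A gives, for **every** $f\in C(Y)$,
$$\sup_y\Big|\frac1N\sum_{n\le N}\mu(n)f(S^ny)\Big|\to0.\tag{2}$$
It also gives the *strong MOMO property*: if $b_1<b_2<\cdots$ and $b_{k+1}-b_k\to\infty$, then
$$\frac1{b_K}\sum_{k<K}\sup_y\Big|\sum_{b_k\le n<b_{k+1}}\mu(n)f(S^ny)\Big|\to0.\tag{3}$$
Thus all three problems have positive answers, and non-triviality can be deleted from the second theorem of [FF].

**Theorem B.**

* *(a) Let $\tau\in C^1(M)$ be positive. If $(h^\tau_{pt})$ and $(h^\tau_{qt})$ are not disjoint for some $0<p<q$, then $\tau$ is trivial, with a transfer function in $L^2$.*
* *(b) Let $\varpi:(0,\infty)\to(0,\infty)$ be non-decreasing, with $\varpi(r)/r\to\infty$ as $r\to0$. There is a non-trivial continuous $\tau>0$ with $|\tau(x)-\tau(y)|\le\varpi(d(x,y))$ such that all the flows $(h^\tau_{pt})$, $p>0$, are isomorphic.*

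In particular, the first theorem of [FF] fails in $\bigcap_{\alpha<1}C^\alpha$.

Recall that $W^s\subset C^1$ for $s>5/2$. In (a), the $C^1$ hypothesis is used only to quote Ratner's joining theorem, on which [FF] also rests. The rest of the proof needs only $W^1$, in place of $W^s$ with $s>2$.

Theorem A comes from a new orthogonality criterion.

**Theorem C.** *Let $a:[0,\infty)\to\mathbb C$ be bounded and Lipschitz. Assume that, as $N\to\infty$,*

* *(i) $\sum_{n\le N}a(rn)\overline{a(sn)}=\int_0^Na(ry)\overline{a(sy)}\,dy+o(N)$ for all positive rationals $r,s$;*
* *(ii) $\sup_{t\in\mathbb R}\big|\int_0^Na(y)y^{-it}dy\big|=o(N)$.*

*Then $\sup_{u\in\mathcal M}\big|\sum_{n\le N}u(n)a(n)\big|=o(N)$.*

The criterion of Kátai [Ka] and [BSZ] requires the correlations in (i) to be small for distinct primes $r,s$. Here they may be large, provided that they agree with their continuous versions. The proof runs the iteration of [MR] over the full frequency range. Only its first level then causes a loss, and hypothesis (i) handles that level.

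### Quoted results

Besides textbook facts, we use the following.

**(R1)** [Ra83, Ra87] For positive $\tau\in C^1(M)$, the flow $h^\tau$ has the finite extension joining property.

**(R2)** [Ra87], as stated in [FF, Theorem 6]. Let $\tau_1,\tau_2\in C^1(M)$ be positive with equal means, and suppose that $h^{\tau_1}$ and $h^{\tau_2}$ are not disjoint. Then there are finite $G$-equivariant covers $\pi_1,\pi_2:\widehat\Gamma\backslash G\to M$ such that $\tau_1\circ\pi_1-\tau_2\circ\pi_2$ is a coboundary.

**(R3)** [Ra91] Ergodic invariant probability measures of unipotent flows are homogeneous.

**(DE)** [DE] A weakly mixing flow is isomorphic to a continuous uniquely ergodic flow on a compact metric space.

**(MV)** [IK, Theorem 9.1] We have $\int_{-T}^T|\sum_{n\le Y}c_nn^{it}|^2dt\ll(T+Y)\sum|c_n|^2$.

**(VK)** For fixed $C$, as $R\to\infty$, uniformly in $|t|\le R^C$,
$$\sum_{R\le p<2R}\frac{\log p}{p^{1-it}}=\int_R^{2R}y^{it-1}dy+o(1)\ll\frac1{1+|t|}+o(1).$$
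This is the standard consequence of Perron's formula and the Vinogradov–Korobov zero-free region [IK, Chapter 8].

## 2. Proof of Theorem C

We may assume $|a|\le1$ and $|a'|\le1$. In this section $p$ denotes a prime. Terms $o(1)$ refer to $N\to\infty$ and are uniform in $u\in\mathcal M$. Implied constants are absolute unless indicated.

### 2.1. Set-up

Fix a smooth $W\ge0$ supported in $[1/2,4]$, with $W(y)=y$ on $[1,2]$. Put
$$A(y)=W(y/N)a(y),\qquad \widehat A(t)=\int_0^\infty A(y)y^{-it}\frac{dy}y,$$
$$F_R(t)=\sum_{N/R<n\le 2N/R}\frac{u(n)}{n^{1-it}},\qquad F=F_1.$$
Plancherel's theorem, applied to $A$ and $yA'$, gives the first estimate below. Hypothesis (ii) and integration by parts give the second:
$$\int|\widehat A(t)|^2\Big(1+\frac{t^2}{N^2}\Big)dt\ll1,\qquad \sup_t|\widehat A(t)|=o(1).\tag{4}$$
By Mellin inversion,
$$\frac1N\sum_{N<n\le2N}u(n)a(n)=\frac1{2\pi}\int\widehat AF\,dt.$$
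By dyadic decomposition, it suffices to show that this is $o(1)$.

For $E\subset\mathbb R$, put
$$\|K\|_E^2=\int_E\frac{|K(t)|^2}{1+t^2/N^2}\,dt,\qquad \|K\|=\|K\|_{\mathbb R}.$$
By (4), and by (MV) on dyadic ranges,
$$\int_E|\widehat AK|\ll\|K\|_E,\qquad \Big\|\sum_{n\le Y}c_nn^{it}\Big\|^2\ll(N+Y)\sum|c_n|^2.\tag{5}$$
In particular $\|F\|\ll1$. Likewise $\|F\|^2_{\{|t|>T\}}\ll N/T$ for $T\ge N$.

### 2.2. Factoring out a prime

A *level* consists of numbers $P,L$ and $Q=P^{e^L}$, with $2\le L\le\log\log P$ and $Q\le N^{1/10}$. Its *points* are the numbers $R=Pe^{k/L}\le Q$, $k=0,1,\dots$. For such $R$, put
$$w_R=\frac1{L^2\log R},\qquad D_R(t)=L\log R\sum_{\substack{R\le p<Re^{1/L}\\ p\le Q}}\frac{u(p)}{p^{1-it}}.$$
Then $\sum_Rw_R\le2$. The Brun–Titchmarsh inequality gives $|D_R|\ll1$.

**Lemma 1.** *For every level, $\|F-\sum_Rw_RD_RF_R\|\ll L^{-1/2}$.*

*Proof.* Write the difference as $\sum_n e_nn^{-1+it}$. If $R(p)$ is the point whose interval contains $p$, then
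$$e_n=u(n)\mathbf 1_{N<n\le2N}-\frac1L\sum_{\substack{p\mid n\\P\le p\le Q}}u(p)u(n/p)\mathbf 1_{N<nR(p)/p\le2N}.$$
Let $\omega_i(n)$ count the primes $p\in[P,Q]$ with $p^i\mid n$. Let $B=(N,e^{1/L}N]\cup(2N,2e^{1/L}N]$. Outside $B$, all the indicators in this formula agree. So $e_n$ is supported in $(N,4N]$, and
$$|e_n|\le|1-\omega_1(n)/L|+2\omega_2(n)/L+2\cdot\mathbf 1_B(n).$$
Since $\sum_{P\le p\le Q}1/p=L+O(1)$, the Turán–Kubilius inequality gives $\sum_{n\le4N}(\omega_1(n)-L)^2\ll NL$. Also $\sum_{n\le4N}\omega_2(n)^2\ll N$, and $B$ contains $O(N/L)$ integers. Thus $\sum|e_n|^2\ll N/L$, and (5) applies. ∎

Fix an integer $j_0\ge20$. For $j\ge j_0$, define level $j$ and an exponent $\alpha_j$ by
$$L_j=4^j,\qquad P_j=\exp(e^{L_j}),\qquad Q_j=\exp(e^{2L_j}),\qquad \alpha_j=\frac1{10}-\frac1j.$$
For large $N$, let $J$ be the largest index with $\log Q_J\le(\log N)^{1/2}$. Then $\log P_J>(\log N)^{1/16}$.

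Call $t$ *$j$-good* if $|D_R(t)|\le R^{-\alpha_j}$ for all points $R$ of level $j$. Let $E_j$ be the set of $t$ whose least good index in $[j_0,J]$ is $j$. Let $E_*$ be the set of $t$ with no such index.

The next two lemmas follow the method of [MR]. We give the proofs because the statements we need differ from theirs.

### 2.3. The intermediate levels

**Lemma 2.** *For $j_0<j\le J$, we have $\|F\|_{E_j}\ll2^{-j}$.*

*Proof.* By Lemma 1,
$$\|F\|_{E_j}\ll2^{-j}+\max_RR^{-\alpha_j}\|F_R\|_{E_j},$$
where $R$ runs over level $j$. Fix such an $R$. Each $t\in E_j$ has $|D_{R'}(t)|>R'^{-\alpha_{j-1}}$ for some point $R'$ of level $j-1$. With $\ell=\lceil\log R/\log R'\rceil$, this gives
$$\|F_R\|_{E_j}^2\le\sum_{R'}R'^{\,2\ell\alpha_{j-1}}\|D_{R'}^\ell F_R\|^2.\tag{6}$$

Write $D_{R'}^\ell F_R=\sum c_nn^{-1+it}$. The coefficients are supported in $(Y,2^{\ell+1}Y]$, where $Y=NR'^{\,\ell}/R\ge N$. They satisfy $|c_n|\le(L_{j-1}\log R')^\ell\rho(n)$, where $\rho(n)$ counts the $\ell$-tuples of primes in $[R',2R')$ whose product divides $n$. For any $Z$,
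$$\sum_{n\le Z}\rho(n)^2\le Z\sum_{p_1,\dots,p_{2\ell}\in[R',2R')}\frac1{\operatorname{lcm}(p_1,\dots,p_{2\ell})}\le Z(2\ell)^{2\ell}.$$
Indeed, there are at most $(2\ell)^{2\ell}$ patterns of equalities among the $p_i$. Each contributes at most $1$, because $\sum_{R'\le p<2R'}1/p\le1$.

We have $\ell\log R'\le2\log R\le2e^{2L_j}$ and $\ell\le2e^{-L_{j-1}}\log R$. So (5) gives
$$\|D_{R'}^\ell F_R\|^2\ll(4\ell L_{j-1}\log R')^{2\ell}\le e^{6L_j\ell}\le R^{12L_je^{-L_{j-1}}}.$$
The sum (6) has at most $Q_{j-1}$ terms. Moreover
$$R'^{\,2\ell\alpha_{j-1}}\le R^{2\alpha_{j-1}}Q_{j-1},\qquad Q_{j-1}\le R^{e^{-2L_{j-1}}}.$$
Since $\alpha_j-\alpha_{j-1}\ge j^{-2}$ and $j>20$, we obtain
$$R^{-2\alpha_j}\|F_R\|_{E_j}^2\ll R^{-2/j^2+12L_je^{-L_{j-1}}+2e^{-2L_{j-1}}}\le P_j^{-1/j^2}\le4^{-j}.\qquad∎$$

### 2.4. The exceptional set

**Lemma 3.** *We have $\int_{E_*}|\widehat AF|=o(1)$.*

*Proof.* Put $T=N^{11/10}$. The range $|t|>T$ contributes $O((N/T)^{1/2})$. It remains to treat $E=E_*\cap[-T,T]$.

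*The set $E$ is small.* Let $R$ be a point of level $J$, and put $\ell=\lceil\log T/\log R\rceil\ll(\log N)^{15/16}$. An integer has at most $\ell!$ ordered factorisations into $\ell$ primes, and $\sum_{R\le p<2R}p^{-2}\le1/R$. Thus (MV) gives
$$\int_{-T}^T|D_R|^{2\ell}\ll(2R)^\ell\,\ell!\,(L_J\log R)^{2\ell}R^{-\ell}=N^{o(1)}.$$
So the set of $|t|\le T$ with $|D_R(t)|>R^{-\alpha_J}$ has measure at most $(TR)^{1/5}N^{o(1)}$. Summing over the $N^{o(1)}$ points $R$ gives $|E|\le N^{1/4}$ for large $N$.

Now fix $L\ge2$ and $\delta>0$. For the rest of the proof, $R$ is a point of the level with this $L$ and with $Q=N^{1/10}$.

*The integral $\int_E|F_R|^2$ is $O(1)$.* This is the Halász–Montgomery argument. Put $Y=N/R\ge N^{9/10}$ and $K(t)=\sum_nW(n/Y)n^{it}$. Use Mellin inversion and move the contour to $\Re s=0$, where $|\zeta(iy)|\ll(2+|y|)^{1/2}\log(2+|y|)$. This gives
$$|K(t)|\ll\frac Y{1+t^2}+T^{1/2}\log T\qquad(|t|\le2T).$$
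Since $W\ge\mathbf 1_{[1,2]}$, duality and Schur's test yield
$$\int_E|F_R|^2\le\Big(\sup_{t\in E}\int_E|K(t-t')|\,dt'\Big)\sum_{Y<n\le2Y}\frac1{n^2}\ll\frac{Y+|E|T^{1/2}\log T}{Y}\ll1.$$

*The set $\{|t|\le T:|D_R(t)|>\delta\}$ has measure $O_{L,\delta}(1)$.* Let $t_1,\dots,t_k$ be $B$-separated points of this set. For suitable unimodular $\eta_i$,
$$k\delta\le\sum_i\eta_iD_R(t_i)\le L\sum_{R\le p<2R}\frac{\log p}p\Big|\sum_i\eta_ip^{it_i}\Big|.$$
Since $2T\le R^{12e^L}$, Cauchy–Schwarz and (VK) give
$$k^2\delta^2\ll L^2\big(k+k^2(B^{-1}+o(1))\big).$$
If $B$ is a large constant multiple of $L^2/\delta^2$, then $k\ll L^2/\delta^2$. Taking a maximal $B$-separated subset proves the claim.

Lemma 1, Cauchy–Schwarz and (4) now give
$$\int_E|\widehat AF|\ll L^{-1/2}+\max_R\Big(\int_{-T}^T|\widehat AD_R|^2\Big)^{1/2}\ll L^{-1/2}+\delta+O_{L,\delta}(\sup|\widehat A|).$$
Let $N\to\infty$, and then let $L\to\infty$ and $\delta\to0$. ∎

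### 2.5. The first level

Put $\varepsilon=2^{-j_0}$. Lemmas 2 and 3 give
$$\int_{\mathbb R\setminus E_{j_0}}|\widehat AF|\ll\varepsilon+o(1).\tag{7}$$
From now on, $R$ runs over level $j_0$, which does not depend on $N$. On $E_{j_0}$ we have $\max_R|D_R|\le\varepsilon$.

Each $D_R(t)$ is a fixed linear form $d_R$ evaluated at the point $z(t)=(u(p)p^{it})_{P_{j_0}\le p\le Q_{j_0}}$ of a closed polydisc. By Stone–Weierstrass there is a polynomial $\phi$ in $z,\bar z$, with $0\le\phi\le1$ on the polydisc, such that

* $\phi\ge1-\varepsilon$ where $\max_R|d_R|\le\varepsilon$;
* $\phi\le\varepsilon$ where $\max_R|d_R|\ge2\varepsilon$.

Put $\Phi(t)=\phi(z(t))$. Then $|\Phi D_R|\ll\varepsilon$ on all of $\mathbb R$, and $1-\Phi\le\varepsilon$ on $E_{j_0}$. By (5), (7) and Lemma 1,
$$\int\widehat AF=\sum_Rw_R\int\widehat A\,\Phi D_RF_R+O(\varepsilon)+o(1).\tag{8}$$

Expand $\Phi(t)D_R(t)=\sum_r\gamma_rr^{it}$. Here $r$ runs over a finite set of positive rationals. This set, and a bound for the $\gamma_r$, are independent of $N$ and $u$. The function
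$$B_R(y)=\sum_r\gamma_rA(ry)$$
has Mellin transform $\widehat A\,\Phi D_R$. Therefore
$$\Big|\frac1{2\pi}\int\widehat A\,\Phi D_RF_R\Big|^2=\Big|\sum_{N/R<n\le2N/R}\frac{u(n)B_R(n)}n\Big|^2\ll\sum_{n\ge1}\frac{|B_R(n)|^2}n.$$

The weight $W(ry/N)W(sy/N)/y$ is supported on $y\asymp_{r,s}N$ and has total variation $O_{r,s}(1/N)$. So (i) and partial summation give
$$\sum_n\frac{A(rn)\overline{A(sn)}}n=\int_0^\infty A(ry)\overline{A(sy)}\,\frac{dy}y+o(1).$$
Expanding the square and using Plancherel's theorem, we get
$$\sum_n\frac{|B_R(n)|^2}n=\int_0^\infty|B_R|^2\frac{dy}y+o(1)=\frac1{2\pi}\int|\widehat A\,\Phi D_R|^2+o(1)\ll\varepsilon^2+o(1).$$
By (8), $\int\widehat AF\ll\varepsilon+o(1)$. Since $j_0$ is arbitrary, Theorem C follows. ∎

## 3. Proof of Theorem A

The diagonal joining shows that $(T_t)$ is weakly mixing. By (DE), we may take it to be a continuous uniquely ergodic flow on a compact metric space $Z$.

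Such a flow has a uniquely ergodic time-one map. Indeed, the flow average of any $T_1$-invariant probability measure is the flow-invariant one, which is $T_1$-ergodic and hence extremal.

We first prove (1) for $(Z,T_1)$. Let $f\in C(Z)$ have mean zero, with $|f|\le1$. The functions $\delta^{-1}\int_0^\delta f\circ T_s\,ds$ converge uniformly to $f$ as $\delta\to0$. So we may assume that $f$ is uniformly Lipschitz along orbits.

**Step 1: two uniform limits.** For positive rationals $r,s$, we claim that, as the integer $H\to\infty$,
$$\sup_{z,z'}\Big|\sum_{n=0}^{H-1}f(T_{rn}z)\overline{f(T_{sn}z')}-\int_0^Hf(T_{ry}z)\overline{f(T_{sy}z')}\,dy\Big|=o(H),\tag{9}$$
$$\sup_{z,\theta}\Big|\int_0^Hf(T_yz)e^{-i\theta y}dy\Big|=o(H).\tag{10}$$

Put $\Theta_t=T_{rt}\times T_{st}$, and let $\rho$ be an ergodic $\Theta_1$-invariant probability measure. Then $\bar\rho=\int_0^1(\Theta_t)_*\rho\,dt$ is ergodic for the flow $(\Theta_t)$. By unique ergodicity it is a joining. By (W) it is weakly mixing, and so it is $\Theta_1$-ergodic. Extremality gives $\rho=\bar\rho$.

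Hence the continuous function $f\otimes\bar f-\int_0^1(f\otimes\bar f)\circ\Theta_t\,dt$ has integral zero for every $\Theta_1$-invariant measure. Its Birkhoff averages therefore tend to zero uniformly. This is (9).

For (10), van der Corput's inequality gives, for fixed $K$,
$$\Big|\frac1H\int_0^Hf(T_yz)e^{-i\theta y}dy\Big|^2\le\frac1{K^2}\iint_{[0,K]^2}\Big|\frac1H\int_0^Hf(T_{y+v}z)\overline{f(T_{y+v'}z)}\,dy\Big|\,dv\,dv'+O\Big(\frac KH\Big).$$
By unique ergodicity, the right side converges uniformly in $z$ to $K^{-2}\iint|\langle f\circ T_v,f\circ T_{v'}\rangle|\,dv\,dv'$. By weak mixing, this tends to $0$ as $K\to\infty$.

**Step 2: broken orbits.** Let $\mathcal B=\{0=b_0<b_1<\cdots\}\subset\mathbb Z$ have density zero. Let $a_0(y)=c_kf(T_yz_k)$ on $[b_k,b_{k+1})$, where $|c_k|\le1$ and $z_k\in Z$ are arbitrary. We claim that
$$\sup_{u\in\mathcal M}\Big|\sum_{n\le N}u(n)a_0(n)\Big|=o(N).\tag{11}$$
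The function $a=a_0\cdot\min(1,\operatorname{dist}(\cdot,\mathcal B))$ is bounded and Lipschitz. It equals $a_0$ at the integers outside $\mathcal B$. So it suffices to check the hypotheses of Theorem C for $a$.

For (i), fix $H$ and cut $[0,N]$ into intervals $[kH,(k+1)H]$. For all but $o(N)$ of them, the dilates by $r$ and by $s$ are at distance at least $1$ from $\mathcal B$. Apply (9) to these intervals. Then let $N\to\infty$, followed by $H\to\infty$.

For (ii), it suffices to consider $\int_N^{2N}a(y)y^{-it}dy$. Fix $K$. If $|t|\ge KN$, integration by parts bounds this by $O_f(N/K)$. If $|t|\le KN$, then on any interval $[y_0,y_0+H]\subset[N,2N]$,
$$y^{-it}=y_0^{-it}e^{-i(t/y_0)(y-y_0)}+O(KH^2/N).$$
Cutting into such intervals and applying (10) bounds the integral by $o(N)$, uniformly for $|t|\le KN$. As $K$ is arbitrary, (ii) holds.

**Step 3: proof of (1) for $(Z,T_1)$.** Suppose that the average in (1) is at least $\delta>0$ for some $H_i\to\infty$, $N_i\ge H_i$ and $u_i\in\mathcal M$. Put $K_i=N_i+H_i$ and $K_0=0$. Passing to a subsequence, assume $H_i\ge iK_{i-1}$.

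By the pigeonhole principle, some residue class $C_i$ modulo $H_i$ satisfies
$$\sum_{n\le N_i,\ n\in C_i}H_i\,\mathcal A_{H_i}(f,u_i;n)\ge\delta N_i.$$
On each of the corresponding disjoint blocks $[n,n+H_i)$, put $a_i(y)=c_nf(T_{y-n}z_n)$. Here $z_n$ attains the supremum in $\mathcal A_{H_i}$, and the unimodular constant $c_n$ makes the block sum non-negative. Put $a_i=0$ elsewhere. Then $\sum_nu_i(n)a_i(n)\ge\delta N_i$.

Define $a_0=a_i$ on $[K_{i-1},K_i)$. Since $H_i\to\infty$ and the $K_i$ grow at least geometrically, the break points of $a_0$ have density zero. But
$$\Big|\sum_{n<K_i}u_i(n)a_0(n)\Big|\ge\delta N_i-2K_{i-1}\ge(\delta/2-2/i)K_i.$$
This contradicts (11).

**Step 4: other models and factors.** Transfer between models goes back to [AKLR]. Here is a direct argument.

Let $\psi:Z\to Y$ be a measurable factor map, and let $\nu$ be the invariant measure of $S$. Let $\varphi\in C(Y)$ have mean zero, and let $\varepsilon>0$. Choose $f\in C(Z)$ of mean zero with $\|\varphi\circ\psi-f\|_{L^1}<\varepsilon$. Choose $H_0$ for which the supremum in (1), for $f$, is less than $\varepsilon$. The function
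$$\Delta(y)=\min_{z\in Z}\frac1{H_0}\sum_{k<H_0}|\varphi(S^ky)-f(T_kz)|$$
is continuous, and $\int\Delta\,d\nu<\varepsilon$. Averaging over shifts by $k<H_0$ gives
$$\mathcal A_H(\varphi,u;n)\le\frac1H\sum_{l<H}\mathcal A_{H_0}(f,u;n+l)+\sup_y\frac1H\sum_{l<H}\Delta(S^ly)+\frac{2H_0\|\varphi\|_\infty}H.$$
Average over $n\le N$, where $N\ge H$. The first term contributes at most $2\varepsilon$. By unique ergodicity, the second tends to $\int\Delta\,d\nu$ as $H\to\infty$. This proves (1) for $(Y,S)$.

**Step 5: the examples.**

*(b)* The flow is weakly mixing. Otherwise it has a periodic circle flow as a factor. The graph joining would make it a finite extension of that flow, and hence periodic. So the product joining of two rescalings is weakly mixing.

Any other ergodic joining is a $d$-point extension of a weakly mixing flow, with uniform fibre measures. Consider a set invariant under a time-$t_0$ map, $t_0\ne0$. Its fibre measure is constant, so its measure lies in $d^{-1}\mathbb Z$. An eigenfunction with non-zero eigenvalue would produce such sets of every measure in $[0,1]$. So the joining is weakly mixing.

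*(a)* For $\tau\in C^1$, use (R1) and (b). A trivial time change is isomorphic to a constant one. These flows are uniquely ergodic by Furstenberg's theorem, so $(M,h_1^\tau)$ is itself one of the systems covered by (1).

*(c)* By (R3), an ergodic joining is the invariant measure on a closed orbit of a connected subgroup $L$ of the square of the group. Both marginals are Haar, so $\operatorname{Lie}(L)$ projects onto both semisimple factors. Its radical projects to zero in both, so $L$ is semisimple. By Moore's theorem, the ergodic flow on this orbit is mixing. ∎

## 4. Proof of Theorem B(a)

Write $\mathsf g_tF=F\circ g_t$ and $\mathsf h_sF=F\circ h_s$. Unmarked norms are now $L^2$ norms. The commutation relations give
$$\mathsf g_tU=e^tU\mathsf g_t,\qquad \mathsf g_{-t}I_{e^tT}=e^tI_T\mathsf g_{-t}.\tag{12}$$
Conjugation by the geodesic flow gives
$$(h^\tau_{pt})\cong(h_t^{\tau_p}),\qquad \tau_p=\mathsf g_{-\log p}\,\tau.\tag{13}$$

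The following extends the cocycle rigidity lemma [FF, Lemma 1] from $W^s$, $s>2$, to $W^1$.

**Proposition 4.** *If $F\in W^1(M)$ is a coboundary, then $\sup_{T>0}\|I_TF\|<\infty$.*

*Deduction of Theorem B(a).* Put $f=\tau-\int\tau\,dm$ and $\eta(T)=\|I_Tf\|/T$. By (13), (R2) and Proposition 4 on $\widehat\Gamma\backslash G$, the functions $I_T(\tau_p\circ\pi_1-\tau_q\circ\pi_2)$ are bounded in $L^2$. The covers preserve measure, so (12) gives
$$|\eta(pT)-\eta(qT)|\ll1/T.$$
By the mean ergodic theorem, $\eta(T)\to0$. Telescoping along $T(q/p)^k$, $k\ge0$, gives $\eta(T)\ll1/T$. Thus $I_Tf$ is bounded in $L^2$. Any weak limit point $v$ of $-T^{-1}\int_0^TI_rf\,dr$ as $T\to\infty$ satisfies $Uv=f$. ∎

*Proof of Proposition 4.* Constants may depend on $F$ and $M$. Put
$$Y(t)=\mathsf g_{-t}I_{e^t}F=e^tI_1\mathsf g_{-t}F.$$
Since $F$ is a coboundary, the family $\{Y(t)\}$ is tight, that is, bounded in probability. In particular $F$ has mean zero. We must show that $Y$ is bounded in $L^2$ for $t\ge0$.

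**Step 1: a differential equation.** We use Ratner's differential equation method, as applied to ergodic integrals by Ravotti [Rav].

The Casimir operator $\square=-X^2+X-UV$ splits $L^2_0(M)$ into orthogonal invariant eigenspaces $\mathcal H_\nu$. Each is a finite sum of irreducible representations. The positive eigenvalues form a discrete set bounded away from $0$. The others have the form $n-n^2$, $n\ge1$. A subscript $\nu$ denotes projection to $\mathcal H_\nu$.

We have $Y'=e^tI_1\mathsf g_{-t}(1-X)F$. Using $X^2-X=-\square-UV$, $I_1U=\mathsf h_1-1$ and (12), we get
$$Y_\nu''-Y_\nu'+\nu Y_\nu=R_\nu,\qquad R_\nu(t)=-(\mathsf h_1-1)\mathsf g_{-t}VF_\nu.\tag{14}$$
This holds for smooth $F$, and by approximation for $F\in W^1$. Note that $\|R_\nu(t)\|\le2\|VF_\nu\|$. The characteristic roots are $z_\pm=\frac12\pm\sqrt{\frac14-\nu}$.

If $\Re z\ne0$, then $\partial_t-z$ has an inverse on bounded continuous $\mathcal H_\nu$-valued functions on $\mathbb R$, of norm at most $1/|\Re z|$. For $\nu\ne0$, the numbers $|\Re z_\pm|$ are bounded below. So $B_\nu=(\partial_t-z_+)^{-1}(\partial_t-z_-)^{-1}R_\nu$ satisfies
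$$\|B_\nu(t)\|+\|(\partial_t-z_\pm)B_\nu(t)\|\ll\|VF_\nu\|.$$
By orthogonality, $\sum_{\nu\neq0}B_\nu$ is bounded. The difference $P_\nu=Y_\nu-B_\nu$ solves the homogeneous equation.

For $\nu=0$, we have $Y_0'=(\partial_t-1)^{-1}R_0+e^tC$. Here $C=0$, because $\|Y_0(t)\|=o(e^t)$. So $Y_0'$ is bounded. This argument applies to every $F_0\in W^1\cap\mathcal H_0$, and shows that
$$\|I_TF_0\|\ll_{F_0}1+\log T\qquad(T\ge1).\tag{15}$$

**Step 2: all $P_\nu$ vanish.** If $\nu=n-n^2$ with $n\ge2$, the roots are $n$ and $1-n$. Since $\|P_\nu(t)\|\ll1+e^t$ on all of $\mathbb R$, we get $P_\nu=0$.

If $\nu>1/4$, write $P_\nu=e^{z_+t}C_\nu^++e^{z_-t}C_\nu^-$. Then $(z_\pm-z_\mp)C_\nu^\pm=((\partial_t-z_\mp)P_\nu)(0)$. Discreteness of the spectrum gives $|z_+-z_-|\gg|z_\pm|\gg1$. Hence
$$\|C_\nu^\pm\|\ll\|F_\nu\|+\|XF_\nu\|+\|VF_\nu\|.$$
So $e^{-t/2}\sum_{\nu>1/4}P_\nu(t)$ converges in $L^2$, uniformly in $t$, to an almost periodic function. The finitely many $\nu\in(0,1/4]$ contribute terms $t^ke^{\beta t}C$, with $k\in\{0,1\}$ and $\beta>0$.

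Suppose that some $P_\nu\ne0$, and let $t^ke^{\beta t}$ be the fastest growth rate that occurs. By (15), $Y(t)/(t^ke^{\beta t})$ is a non-zero almost periodic function plus $o(1)$ in $L^2$. It therefore has a non-zero $L^2$ limit along a sequence $t\to\infty$. This contradicts tightness.

Thus $Y=Y_0+O(1)$ in $L^2$. Integrating (14) for $\nu=0$, and using that $Y_0'$ is bounded, we get
$$Y(t)=(\mathsf h_1-1)W_t+O(1),\qquad W_t=\int_0^t\mathsf g_{-s}VF_0\,ds,\qquad\|XW_t\|\ll1.\tag{16}$$

**Step 3: an $L^4$ estimate.** The space $\mathcal H_0$ is a finite sum of discrete series representations of weight $\pm2$. Each has the standard Kirillov model on $L^2(\mathbb R,dy)$, in which
$$\mathsf g_sw(y)=w(y+s),\qquad\mathsf h_sw(y)=e^{\pm ise^y}w(y).$$
In this model $\omega(y)=e^y\exp(-e^y)$ is the vector of weight $\pm2$, so it corresponds to a smooth function on $M$. Note that $\int_{\mathbb R}\omega\,dy=1$ and $c*\omega=\int c(s)\mathsf g_{-s}\omega\,ds$. We claim that
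$$\|c*\omega\|_{L^4(M)}\ll\|c\|_{L^2(\mathbb R)}.\tag{17}$$

Consider $\Lambda=\int_M\prod_{i=1}^4\mathsf g_{s_i}\omega_i\,dm$, where $s_1\le\dots\le s_4$ and each $\omega_i$ is $\omega$ or its complex conjugate on $M$. By invariance, take $s_1=0$, and put $d=s_2-s_1$. By (12), the product of the last three factors has $U$-derivative $O(e^{-d})$ in supremum norm.

Average the integrand over $h_r$, $0\le r\le T$, with $T=e^{d/2}$. By (15),
$$|\Lambda|\ll T^{-1}\|I_T\omega\|+Te^{-d}\ll e^{-(s_2-s_1)/3}.$$
The Weyl element reverses the geodesic flow and multiplies $\omega$ by a unimodular scalar. So also $|\Lambda|\ll e^{-(s_4-s_3)/3}$. Hence $|\Lambda|\ll e^{-(s_2-s_1)/6}e^{-(s_4-s_3)/6}$.

Expanding the fourth power and applying Young's inequality proves (17) for compactly supported $c$. The general case follows by density.

**Step 4: conclusion.** In each irreducible summand of $\mathcal H_0$, let $w$ represent the component of $W_t$, and put $c=w\mathbf 1_{y>0}$. Define $\kappa=\kappa(t)\ge0$ by $\kappa^2=\sum\|c\|^2$, summing over the summands.

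By (16), $\|w'\|\ll1$. Thus $|w(0)|^2\le2\|c\|\|w'\|\ll\kappa$, and $|w(y)|\ll\sqrt\kappa+\sqrt{|y|}$. It follows that
$$\|(\mathsf h_1-1)(w-c)\|^2\le\int_{-\infty}^0e^{2y}|w|^2dy\ll1+\kappa.$$
Since $\int_0^y\cos(e^s)\,ds$ is bounded for $y\ge0$, integration by parts gives
$$\|(\mathsf h_1-1)c\|^2=2\|c\|^2-2\int_0^\infty\cos(e^y)|w|^2dy=2\|c\|^2+O(\kappa).$$
Finally, $\|c-c(\cdot-s)\|\le|s|\|w'\|+|s|^{1/2}|w(0)|$, so $\|c-c*\omega\|\ll1+\sqrt\kappa$.

Put $Z_t=(\mathsf h_1-1)\sum c*\omega$. These estimates, together with (16) and (17), give
$$\|Y(t)-Z_t\|\ll1+\sqrt\kappa,\qquad\|Z_t\|=\sqrt2\,\kappa+O(1+\sqrt\kappa),\qquad\|Z_t\|_{L^4}\ll\kappa.$$
Suppose that $\kappa(t)\to\infty$ along a sequence. By tightness, $Z_t/\kappa\to0$ in measure. Being bounded in $L^4$, it then tends to $0$ in $L^2$. This contradicts the middle estimate. So $\kappa$ is bounded, and hence so is $Y$. ∎

## 5. Proof of Theorem B(b)

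We construct smooth functions $f_n$ and times $1=T_1<T_2<\cdots$ by induction on $n\ge2$.

**The function $v_n$.** Choose a smooth $\psi\ge0$ such that $B=\{\psi>0\}$ is non-empty and $B'=\bigcup_{|s|\le n}g_sB$ has measure at most $2^{-n}$.

By ergodicity, the measure of $\bigcup_{0\le s\le L}g_sB$ tends to $1$ as $L\to\infty$. It is at most $1/4$ for $L=0$, and grows by at most $1/4$ when $L$ grows by $1$. So it lies in $[1/4,1/2]$ for some integer $L\ge1$. Put
$$v_n=\int_0^Le^{-s}\mathsf g_{-s}\psi\,ds\ \ge0.$$
Then $m(v_n=0)\ge1/2$ and $m(v_n>0)\ge1/4$. After multiplying $\psi$ by a large constant, we have
$$m(v_n\ge M_n)\ge\tfrac15,\qquad M_n=n+1+\sum_{2\le i<n}\|v_i\|_\infty.$$
Since $e^\sigma\mathsf g_\sigma v_n=\int_{-\sigma}^{L-\sigma}e^{-s}\mathsf g_{-s}\psi\,ds$, we also have
$$m\big(e^\sigma\mathsf g_\sigma v_n\ne v_n\big)\le m(B'\cup g_LB')\le2^{1-n}\qquad(|\sigma|\le n).\tag{18}$$

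**The function $f_n$.** For large $k$, put $w_n=\mathsf g_kv_n$ and
$$f_n=Uw_n=e^{-k}\mathsf g_kUv_n.$$
The map $g_k$ has Lipschitz constant $O(e^k)$. So $\|f_n\|_\infty\le C_ne^{-k}$ and $\operatorname{Lip}(f_n)\le C_n$, with $C_n$ independent of $k$. Because $\varpi(r)/r\to\infty$, we can fix $k$ so large that
$$\|f_n\|_\infty\le2^{-n}/T_{n-1},\qquad|f_n(x)-f_n(y)|\le2^{-n}\varpi(d(x,y)).$$

**The time $T_n$.** The horocycle flow is mixing. So we can choose $T_n>T_{n-1}$ such that
$$E_n=\{w_n=0,\ w_n\circ h_{T_n}\ge M_n\}$$
has measure at least $1/11$. This completes the induction.

Put $f=\sum_{n\ge2}f_n$ and $\tau=1+f$. Then $\tau$ is continuous, has mean $1$, satisfies $\tau\ge1/2$, and has the required modulus of continuity.

**The function $\tau$ is non-trivial.** On $E_n$,
$$I_{T_n}f\ge M_n-\sum_{2\le i<n}\|v_i\|_\infty-T_n\sum_{i>n}\|f_i\|_\infty\ge n.$$
So the family $\{I_Tf\}$ is not tight, and $f$ is not a coboundary.

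**All rescalings are isomorphic.** Fix $\sigma\in\mathbb R$. By (12),
$$\mathsf g_\sigma f_n-f_n=U\xi_n,\qquad \xi_n=e^\sigma\mathsf g_\sigma w_n-w_n.$$
By (18) and the Borel–Cantelli lemma, $\xi=\sum_n\xi_n$ is a finite sum almost everywhere. Hence, for each $T$,
$$I_T(\mathsf g_\sigma\tau-\tau)=\xi\circ h_T-\xi\quad\text{a.e.}$$
So $\tau_p-\tau$ is a coboundary for every $p>0$. By (13), $(h^\tau_{pt})\cong(h^\tau_t)$. ∎

## References

[ADKL] J. Aaronson, A. I. Danilenko, J. Kułaga-Przymus, M. Lemańczyk, *Unveiling universality, encloseness, and orthogonality in dynamics*, arXiv:2604.21392.

[AKLR] E. H. El Abdalaoui, J. Kułaga-Przymus, M. Lemańczyk, T. de la Rue, *Möbius disjointness for models of an ergodic system and beyond*, arXiv:1704.03506.

[BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Möbius from horocycle flows*, arXiv:1110.0992.

[DE] M. Denker, E. Eberlein, *Ergodic flows are strictly ergodic*, Adv. Math. 13 (1974).

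[FaK] B. Fayad, A. Kanigowski, *Multiple mixing for a class of conservative surface flows*, Invent. Math. 203 (2016).

[FF] L. Flaminio, G. Forni, *Orthogonal powers and Möbius conjecture for smooth time changes of horocycle flows*, arXiv:1811.04652.

[FH] N. Frantzikinakis, B. Host, *The logarithmic Sarnak conjecture for ergodic weights*, Ann. of Math. 187 (2018).

[FKL] S. Ferenczi, J. Kułaga-Przymus, M. Lemańczyk, *Sarnak's conjecture – what's new*, arXiv:1710.04039.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[Ka] I. Kátai, *A remark on a theorem of H. Daboussi*, Acta Math. Hungar. 47 (1986).

[KLU] A. Kanigowski, M. Lemańczyk, C. Ulcigrai, *On disjointness properties of some parabolic flows*, Invent. Math. 221 (2020).

[MR] K. Matomäki, M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).

[Ra83] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).

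[Ra87] M. Ratner, *Rigid reparametrizations and cohomology for horocycle flows*, Invent. Math. 88 (1987).

[Ra91] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991).

[Rav] D. Ravotti, *Asymptotics and limit theorems for horocycle ergodic integrals à la Ratner*, J. Éc. polytech. Math. 10 (2023).
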